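\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\rn}{\mathbb R^d}
\newcommand{\tn}{\mathbb T^d}
\newcommand{\zn}{\mathbb Z^d}
\newcommand{\DD}{\mathscr D}
\newcommand{\KK}{\mathscr K}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\Dt}{\mathcal D}
\newcommand{\Sol}{\mathcal S}
\newcommand{\Res}{\mathcal R}
\newcommand{\EE}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

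\begin{document}
\title{\bf The optimal differentiability for a positive measure of KAM tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $d\ge2$ and $l>(3d+1)/2$. Consider a non--degenerate nearly integrable Hamiltonian system with $d$ degrees of freedom, whose integrable part and perturbation are both of class $C^l$. We prove that its KAM tori fill the phase space up to a set of measure $O(\sqrt\e)$, where $\e$ is the $C^l$--norm of the perturbation. Conversely, for $l=(3d+1)/2$, every smooth integrable Hamiltonian with positive definite Hessian has arbitrarily $C^l$--small perturbations whose KAM tori form a null set. The critical regularity is therefore $(3d+1)/2$, and not the conjectured value $2d$.
\end{abstract}

\tableofcontents

\section{Introduction}

According to KAM theory \cite{Kol,Arn}, most invariant tori of a non--degenerate integrable Hamiltonian $K(y)$ survive the addition of a small and sufficiently smooth perturbation $P(y,x)$. We are concerned with the amount of smoothness that is needed.

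\begin{question}\label{q}
Fix the number $d\ge 2$ of degrees of freedom. For which $l$ does every $C^l$--small perturbation of every non--degenerate integrable $C^l$ Hamiltonian have a set of KAM tori of positive measure?
\end{question}

For \emph{one torus with prescribed frequency}, the critical exponent is $2d$. Building on work of Moser \cite{Mos} and P\"oschel \cite{Pos82}, Salamon \cite{Sal} proved persistence for $l>2d$. Albrecht \cite{Alb} reached $C^{2d}$ under a Dini condition, for a null set of frequencies; see also the recent refinements \cite{Pau1,Pau2}. For $l<2d$ a prescribed torus can be destroyed, as shown by Herman \cite{Her83} in the setting of twist maps and by Cheng and Wang \cite{CW} for every $d$. For flows on tori, less smoothness suffices under additional conditions on the Fourier series of the perturbation \cite{Pos21,TL}.

For \emph{a set of tori of positive measure}, P\"oschel \cite{Pos82} required $K$ analytic and $l>3d-1$. Bounemoura \cite{Bou} treated $P\in C^l$ and $K\in C^{l+2}$ with $l>2d$, and bounded the measure of the complement of the tori by $O(\sqrt\e)$, where $\e=\|P\|_{C^l}$. Koudjinan \cite{Kou} allowed $K,P\in C^l$, with the weaker bound $O(\e^{1/2-\nu/l})$ for $l>2\nu>2d$. In the opposite direction, Herman \cite{Her90} destroyed all invariant Lagrangian graphs for $l<d+1$ (see \cite{Wan}). As far as we know, the range $d+1\le l\le 2d$ has remained open. The expected answer is recorded in \cite{Kou}, where its ``if'' part is proved.

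\begin{conjecture}\label{conj}
The property in Question~\ref{q} holds if and only if $l>2d$.
\end{conjecture}

We show that this is false for every $d\ge2$, and we answer Question~\ref{q} for all $l$, the endpoint included. In brief (see \S\ref{sec:thm} for the full statements):

\begin{theorem}
The property in Question~\ref{q} holds if and only if
\[ l>l_*:=\frac{3d+1}{2}. \]
In this whole range, the complement of the KAM tori has measure $O(\sqrt\e)$.
\end{theorem}

Compared with \cite{Bou,Kou}, we save $(d-1)/2$ derivatives of the perturbation. We also obtain the optimal measure bound with no extra derivative of $K$, which improves \cite{Kou} even when $l>2d$.

The value $l_*$ has a simple heuristic explanation. A ball of radius $1/N$ in action space meets about $N^{d-1}$ resonances of order $N$. By Parseval's identity, the corresponding Fourier coefficients of $P$ cannot all be as large as $\e N^{-l}$. Most of them are at most $\e N^{-l-(d-1)/2}$. The width of a resonance is the square root of its coefficient, and there are about $N^d$ resonances of order $N$ in all. Together they occupy a measure of order $\sqrt\e\,N^{(l_*-l)/2}$.

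The difficulty is that the relevant Fourier coefficients are those on the \emph{perturbed} tori. Their parametrizations depend on the frequency far too roughly for this count to be repeated. Our main new tool, Lemma~\ref{mix}, is an $L^2$ bound for Birkhoff integrals over a family of tori which needs no bound on the frequency derivative of the parametrizations. With it, we discard at each KAM step a small set of frequencies that depends on $P$. For the converse, we use perturbations with random signs on thin flow tubes. A perturbation of size $\vartheta^2$ in $C^{l_*}$ removes a fraction of order $\vartheta$ of the frequencies, and this can be iterated.

Several ingredients are borrowed. Analytic smoothing goes back to Moser \cite{Mos}, the spacing argument for small divisors is that of R\"ussmann \cite{Rus}, and extensions to all frequencies appear in \cite{CG,Pos82}. The observation that the graph is Lipschitz in the frequency, even when the parametrization may not be, is due to Bounemoura \cite{Bou}. Lemma~\ref{mix} is in the spirit of positive commutator estimates \cite{Mou} and velocity averaging \cite{GLPS}. Lemma~\ref{comp} adapts an $L^2$ comparison argument from weak KAM theory \cite{EG}.

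\section{Notation}

\begin{itemize}
\item $\tn:=\rn/2\pi\zn$, and $\tn_s$ is the complex strip $|\im\theta|<s$. We write $|\cdot|$ for Euclidean and operator norms, $a\cdot b:=\sum a_ib_i$, and $\meas$ for Lebesgue outer measure.
\item Subscripts $y,x,\theta,\om$ denote derivatives. Gradients are columns. A subscript in a norm, as in $C^m_x$, indicates the variable that is differentiated.
\item For $f$ on $\tn$, $\av f$ is its average, $f_k$ ($k\in\zn$) are its Fourier coefficients, and $D_\om f:=\om\cdot\partial_\theta f$.
\item $\Delta^\tau_\alpha:=\{\om\in\rn:\ |k\cdot\om|\ge\alpha|k|^{-\tau}\ \text{for all }0\ne k\in\zn\}$.
\item $C^l$ is the usual H\"older space of functions with bounded derivatives, and $\phi^t_H$ is the flow of $\dot y=-H_x$, $\dot x=H_y$.
\item $C$ and $c$ are positive constants that may change from line to line.
\end{itemize}

\begin{definition}
Let $H\in C^2(\DD\times\tn)$. A \emph{KAM torus} of $H$ with frequency $\om\in\rn$ is the image of a $C^1$ map $u=(v,X):\tn\to\DD\times\tn$ such that $X$ is a diffeomorphism homotopic to the identity, the form $v\cdot dX$ is closed, and
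\begin{equation}\label{inv}
\phi^t_H(u(\theta))=u(\theta+t\om)\qquad\text{for all }t,\theta .
\end{equation}
It is the Lagrangian graph of $Y:=v\circ X^{-1}$. The union of all KAM tori of $H$ is denoted by $\KK(H)$.
\end{definition}

\section{Assumptions}

\begin{itemize}
\item $d\ge2$, and $\DD\subset\rn$ is a bounded domain with Lipschitz boundary.
\item $H(y,x)=K(y)+P(y,x)$, where $K,P\in C^l(\overline\DD\times\tn)$ and $l\ge2$.
\item $K$ is non--degenerate: $\det K_{yy}\ne0$ on $\overline\DD$.
\end{itemize}

\section{Theorems}\label{sec:thm}

\begin{theorem}[Persistence]\label{A}
Let $l>l_*$. There are $\tau>d-1$ and $\e_0,C>0$, depending only on $d,l,K,\DD$, with the following property. If $\|P\|_{C^l}\le\e$ with $0<\e\le\e_0$, then there is a union $\KK$ of KAM tori of $H$ such that
\[ \meas\big((\DD\times\tn)\setminus\KK\big)\le C\sqrt\e . \]
Each of these tori has its frequency in $\Delta^\tau_{\sqrt\e}$, and is the graph of a $C^d$ map which is $C\sqrt\e$--close to a constant in the $C^d$ norm.
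\end{theorem}

Let $c^l$ be the closure of $C^\infty(\overline\DD\times\tn)$ in $C^l$. It is a Banach space, equal to $C^l$ when $l$ is an integer.

\begin{theorem}[Destruction]\label{B}
Let $2\le l\le l_*$, and let $K\in C^\infty(\overline\DD)$ have positive definite Hessian on $\overline\DD$. There is an open ball $\mathscr B\subset c^l$ centered at $0$ such that
\[ \meas\KK(K+P)=0 \]
for all $P$ in a dense $G_\delta$ subset of $\mathscr B$.
\end{theorem}

\begin{remark}
{\bf (i)} The order $\sqrt\e$ is optimal even in the analytic class, as the classical example $|y|^2/2+\e\cos x_1$ shows.

{\bf (ii)} The set of surviving frequencies in Theorem~\ref{A} depends on $P$. By \cite{CW}, this is unavoidable when $l<2d$.

{\bf (iii)} Theorem~\ref{A} needs no convexity. Theorem~\ref{B} is proved for convex $K$, which is enough for Question~\ref{q}. It covers all frequencies, Diophantine or not, but it does not assert that every torus is destroyed.
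\end{remark}

\section{Proof of Theorem~\ref{A}}

\subsection{Birkhoff integrals over a family of tori}

Let $X:\rn\times\tn\to\tn$ be smooth, with $X(\om,\theta)-\theta$ periodic and $|X_\theta-I|\le1/2$. Each $X(\om,\cdot)$ is then a diffeomorphism. It conjugates the linear flow of frequency $\om$ to the flow $\psi^t_\om$ of the vector field $V(\om,\cdot)$ defined by
\begin{equation}\label{defV}
V(\om,X(\om,\theta))=X_\theta(\om,\theta)\,\om .
\end{equation}
In this subsection we identify functions of $(\om,x)$ and of $(\om,\theta)$ through $x=X(\om,\theta)$, but \emph{$\om$--derivatives are taken at fixed $x$}. We put
\[ g^t(\om,x):=g(\om,\psi^t_\om(x)),\qquad \Dt g:=\partial_\theta g=X_\theta^Tg_x,\qquad \nabla g:=(g_\om,g_x). \]
Let $\|\cdot\|$ and $(\cdot,\cdot)$ be the norm and scalar product of $L^2(d\om\,d\theta)$. This norm is equivalent to that of $L^2(d\om\,dx)$. The map $g\mapsto g^t$ is an isometry and commutes with $\Dt$. For real $F\in C^\infty_c(\rn\times\tn)$, set
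\[ a_F(T):=\sup_{0\le t\le T}\Big\|\Dt\int_0^tF^s\,ds\Big\| . \]
Trivially $a_F(T)\le2T\|F_x\|$. The next lemma gives almost square--root growth.

\begin{lemma}\label{mix}
For every $\kappa>0$ there are $\delta_*\in(0,1/4]$ and $C$, depending only on $d$ and $\kappa$, such that the following holds if $|X_\theta-I|\le\delta_*$ and $|V_\om-I|\le\delta_*$.
\begin{itemize}
\item[(i)] For $T\ge T_0>0$,
\[ a_F(T)\le C\,(T/T_0)^{\frac12+\kappa}\big(a_F(T_0)+\|F_\om\|\big). \]
\item[(ii)] If moreover $|V-\om|\le\alpha$ and $|V_x|\le\alpha$, then for $T>0$,
\[ a_F(T)\le C\sqrt T\,\big((1+\alpha T)\|\nabla F\|+\alpha T\|\nabla F_x\|\big). \]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Until $L$ is chosen below, constants depend only on $d$. Variation of constants gives
\[ \partial_\om\psi^t_\om(x)=X_\theta(\om,\theta+t\om)\int_0^t(X_\theta^{-1}V_\om)^s\,ds . \]
Hence, with $B:=(X_\theta^{-1}V_\om)^T=I+O(\delta_*)$,
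\begin{equation}\label{shear}
(g^t)_\om=(g_\om)^t+\Big(\int_0^tB^s\,ds\Big)(\Dt g)^t .
\end{equation}
Put $\bar a(T):=a_F(T)+\|F_\om\|$. Fix $T$, and write $\bar a:=\bar a(T)$ and $G:=\int_0^TF^tdt$. By \eqref{shear} and Fubini's theorem,
\[ G_\om=\int_0^T(F_\om)^t\,dt+\int_0^TB^s\Big(\int_s^T(\Dt F)^t\,dt\Big)ds . \]
The inner integral has norm at most $a_F(T)$. Therefore
\begin{equation}\label{Gom}
\|\Dt G\|\le\bar a,\qquad \|G_\om\|\le CT\bar a .
\end{equation}
Integration by parts in the variables $(\om,x)$ gives
\[ \iint (G^t)_\om\cdot G_x\;d\om\,dx=\iint (G^t)_x\cdot G_\om\;d\om\,dx . \]
We insert \eqref{shear} and use $g_x=(I+O(\delta_*))\Dt g$ and $dx=(1+O(\delta_*))\,d\theta$. By \eqref{Gom}, the left side is $t\,((\Dt G)^t,\Dt G)+O((\delta_*t+T)\bar a^2)$, and the right side is $O(T\bar a^2)$. Taking $t=nT$, we find
\[ \big|((\Dt G)^{nT},\Dt G)\big|\le C(\delta_*+1/n)\,\bar a^2,\qquad n\ge1 . \]
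Let $L\ge2$ be an integer and $\delta_*\le1/L$. Expanding the square gives
\[ \Big\|\sum_{0\le n<m}(\Dt G)^{nT}\Big\|^2\le CL\log L\;\bar a^2\qquad(m\le L). \]
Any interval $[0,t]$ with $t\le LT$ splits into $m\le L$ intervals of length $T$ and a shorter one. Thus $\bar a(LT)\le C(L\log L)^{1/2}\bar a(T)$. Choose $L$ so that this factor is at most $L^{1/2+\kappa}$, and iterate from $T_0$.

(ii) Let $\Gamma_t(\om,x):=\int_0^tF(\om,x+s\om)\,ds$, and let $F_k(\om)$ be the Fourier coefficients of $F$ in $x$. On a line parallel to $k\neq0$, we have $\sup|F_k|^2\le2\int|F_k||\partial_\om F_k|$, and the integral of $\min\{t^2,4|k\cdot\om|^{-2}\}$ is $8t/|k|$. Hence
\[ \|\partial_x\Gamma_t\|^2\le C\sum_{k\ne0}|k|^2\int|F_k|^2\min\{t^2,4|k\cdot\om|^{-2}\}\,d\om\le Ct\|F_x\|\|F_\om\| . \]
In the same way $\|\partial_x^2\Gamma_t\|^2\le Ct\|\nabla F_x\|^2$. With $\Gamma:=T^{-1}\int_0^T\Gamma_t\,dt$ we have
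\[ F=T^{-1}\Gamma_T-V\cdot\Gamma_x+(V-\om)\cdot\Gamma_x . \]
The middle term is a derivative along $\psi^t_\om$, so it contributes at most $2\|\Dt\Gamma\|$ to $a_F(T)$. The trivial bound, applied to the other two terms, gives (ii).
\end{proof}

\subsection{General step of the KAM scheme}

Lowering $l$ if necessary, write $l=l_*+2\mu$ with $0<\mu\le1/8$. Note that $l>3$. For a small $\kappa>0$, put $\tau:=d-1+\kappa$ and $\nu:=\tau+1$.

Fix an invertible real symmetric matrix $Q$, a closed ball $\mathcal B\subset\rn$ and a constant $C_0$. Let $\alpha\in(0,1]$, and let $Y_0:\rn\to\rn$ be smooth with $|\partial_\om Y_0|\le2|Q^{-1}|$. We decrease the $\delta_*$ of Lemma~\ref{mix} so that, for complex matrices $J,S$,
\begin{equation}\label{twist}
|J-I|\le\delta_*,\quad |S-Q|\le\frac1{4|Q^{-1}|}\quad\Longrightarrow\quad |J^{-1}SJ^{-T}-Q|\le\frac1{2|Q^{-1}|} .
\end{equation}

Constants $C$ now depend only on $d,l,\kappa,Q,\mathcal B,C_0$; in particular they do not depend on $\alpha$. Given a large scale $N$, we write
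\[ a\preceq b\quad\text{if}\quad a\le CN^{c\kappa}b,\ \text{ with $c$ depending only on $d$.} \]
This notation is used finitely many times. We fix $\kappa$ so small that $c\kappa\le\mu/4$ each time, and also $4(2d+1)\kappa\le\mu/4$.

For a compact set $\GG\subset\mathcal B\cap\Delta^\tau_\alpha$, let
\[ \WW(\GG,N):=\{\om\in\mathbb C^d:\ \dist(\om,\GG)<\alpha N^{-\nu}\}\times\tn_{1/N} . \]
We consider smooth maps $u=(v,X):\rn\times\tn\to\rn\times\tn$ of $(\om,\theta)$, with $X$ as in the previous subsection and $v\cdot d_\theta X$ closed for each $\om$. Define $V$ by \eqref{defV}, and $Y$ by $Y(\om,X(\om,\theta))=v(\om,\theta)$. From now on $V,Y$ are functions of $(\om,x)$, while $v,X$ are functions of $(\om,\theta)$. Compositions and inverses are taken at fixed $\om$.

\begin{definition}
The pair $(u,\GG)$ is \emph{$(N,\delta)$--adapted} to a real--analytic Hamiltonian $H$ if the following conditions hold.
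\begin{itemize}
\item[(a)] On $\rn\times\tn$,
\[ |X_\theta-I|,\ |V_\om-I|,\ |(Y-Y_0)_\om|\le\delta,\qquad \|V-\om\|_{C^1_x},\ \|Y-Y_0\|_{C^d_x}\le\delta\alpha . \]
\item[(b)] $u$ extends holomorphically to $\WW(\GG,N)$, where
\[ |X_\theta-I|\le\delta,\qquad |v_\theta|\le\delta\alpha,\qquad \alpha|X_\om|+|v_\om|\le N^\tau . \]
\item[(c)] On $\WW(\GG,N)$, the errors $e_0:=H\circ u-\av{H\circ u}$ and $e_1:=X_\theta^{-1}H_y\circ u-\om$ satisfy
\[ |e_0|\le\alpha^2N^{-2d-\mu},\qquad |e_1|\le\alpha N^{-d-\mu}. \]
\end{itemize}
\end{definition}

Joining a point of $\WW(\GG,N)$ to a nearest point of $\GG\times\tn$, we see that (b) implies $|\im v|\le2\alpha/N$ and $|\im X|\le3/N$. So $u$ takes its values in
\[ \mathcal O_N:=\{(y,x):\ |\im y|<4\alpha/N,\ |\im x|<4/N\}. \]

\begin{lemma}\label{step}
Let $N$ be large enough, independently of $\alpha$. Let $H$ and $H'=H+R$ be real--analytic on $\mathcal O_N$, and assume that on this set
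\begin{equation}\label{hyp}
\begin{gathered}
|H'_{yy}-Q|\le\frac1{4|Q^{-1}|},\qquad |H'_{yyy}|\le C_0,\\
|R|+|R_y|+|R_x|+N^{-1}\big(|R_{xx}|+|R_{xy}|\big)\le C_0\,\alpha^2N^{1-l+4l\kappa}.
\end{gathered}
\end{equation}
Let $(u,\GG)$ be $(N,\delta)$--adapted to $H$, with $\delta\le\delta_*$. Then there is a pair $(u',\GG')$ which is $(N^{1+4\kappa},\delta+N^{-\mu/2})$--adapted to $H'$, with $\GG'\subset\GG$ and
\begin{equation}\label{concl}
\meas(\GG\setminus\GG')\le\alpha N^{-\mu},\qquad \|X'-X\|_{C^1_\theta}+\alpha^{-1}\|Y'-Y\|_{C^d_x}\le N^{-\mu/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $M_i:=N^{1+i\kappa}$ for $0\le i\le4$, and
\[ N':=M_4,\qquad b:=\alpha^2N^{1-l},\qquad r:=\alpha N^{-d-\mu},\qquad f:=R\circ u . \]

\noindent{\bf Step 1: Small divisors.}
Let $M=M_i$ with $i\ge1$, let $\om_0\in\GG$, and let $|\om-\om_0|<\alpha M^{-\nu}$. The numbers $k\cdot\om_0$ with $|k|\le M/2$ are $\alpha M^{-\tau}$--separated, and for these $k$ we have $|k\cdot\om|\ge|k\cdot\om_0|/2$. Therefore
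\begin{equation}\label{count}
\#\{k:\ 0<|k|\le M/2,\ |k\cdot\om|\le t\}\le4tM^\tau/\alpha\qquad(t>0).
\end{equation}
In particular $\sum_{0<|k|\le M/2}|k\cdot\om|^{-1}\le C\alpha^{-1}M^\tau\log M$. Define
\[ \Sol_ig:=\sum_{0<|k|\le M_i/2}\frac{g_k(\om)}{\mathbf i\,k\cdot\om}\,e^{\mathbf ik\cdot\theta}. \]
If $g$ is holomorphic and $|g|\le1$ on $\WW(\GG,M_{i-1})$, then $|g_k|\le e^{-|k|/M_{i-1}}$. Since $M_i/M_{i-1}=N^\kappa$, we obtain on $\WW(\GG,M_i)$
\begin{equation}\label{coh}
N|\Sol_ig|+|\partial_\theta\Sol_ig|\preceq\alpha^{-1}N^d,\qquad |D_\om\Sol_ig-g+\av g|\le CN^{-3d}.
\end{equation}
The same holds with any compact subset of $\GG$ in place of $\GG$.

\medskip\noindent{\bf Step 2: Exclusion of frequencies.}
For $f$, the first bound in \eqref{coh} is too weak. We construct $\GG'$, satisfying the measure bound in \eqref{concl}, such that
\begin{equation}\label{good}
|\partial_\theta\Sol_1f|\preceq r\qquad\text{on }\WW(\GG',M_2).
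\end{equation}
Fix $\zeta\in C_c^\infty(\rn)$ equal to $1$ on the $1$--neighborhood of $\mathcal B$, and put
\[ F(\om,x):=\zeta(\om)R(Y(\om,x),x),\qquad \bar F(\om,x):=\zeta(\om)R(Y_0(\om),x). \]
By (a) and \eqref{hyp},
\[ \|\nabla F\|+\|\nabla\bar F\|\preceq b,\qquad \|\nabla\bar F_x\|\preceq Nb,\qquad \|(F-\bar F)_x\|\preceq\alpha Nb . \]
Let $T_0:=\max\{1,(\alpha N)^{-1}\}$. Then $a_F(T_0)\preceq\sqrt{T_0}\,b$. Indeed, if $T_0=1$ this is the trivial bound. Otherwise, apply Lemma~\ref{mix}(ii) to $\bar F$ and the trivial bound to $F-\bar F$. Now Lemma~\ref{mix}(i) gives
\[ a_F(T)\preceq\sqrt T\,b\qquad\text{for}\quad 1/\alpha\le T\le4M_1^\tau/\alpha, \]
because $1\le T/T_0\le4NM_1^\tau$ in this range. If $\om$ is real and $|k\cdot\om|\le1/T$, then $|\int_0^Te^{\mathbf isk\cdot\om}ds|\ge T/2$. So, for the same $T$, Parseval's identity yields
\begin{equation}\label{spec}
\int\zeta(\om)^2\sum_{|k\cdot\om|\le1/T}|k|^2|f_k(\om)|^2\,d\om\preceq b^2/T .
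\end{equation}

Consider the vector
\[ \Phi(\om):=\Big(\frac{|k|f_k(\om)}{k\cdot\om}\Big)_{0<|k|\le M_1/2}, \]
with the $\ell^1$ norm $|\Phi|_1$. By Step 1, it is holomorphic and $|\Phi|_1\preceq\alpha N^d$ for $\dist(\om,\GG)<\alpha M_1^{-\nu}$. Let $h:=\alpha M_2^{-\nu}$, and let $\GG^h$ be the real $h$--neighborhood of $\GG$. On $\GG^h$ write $|\Phi|_1=\Phi^>+\Phi^\le$, according to whether $|k\cdot\om|>\alpha$ or $|k\cdot\om|\le\alpha$.

By \eqref{count}, the sum of $|k\cdot\om|^{-2}$ over the indices in $\Phi^>$ is at most $CM_1^\tau\alpha^{-2}$. Since $|f_\theta|\preceq b$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{far}
\Phi^>\preceq\alpha^{-1}N^{(d-1)/2}\,b=\alpha N^{-d-2\mu}.
\end{equation}
This identity between exponents is where the value of $l_*$ enters.

Split $\Phi^\le$ into the shells $1/(2T)<|k\cdot\om|\le1/T$, with $T=2^n/\alpha$ and $n\ge0$. By \eqref{count}, a shell has at most $4M_1^\tau/(\alpha T)$ elements, so only $O(\log N)$ values of $T$ occur. By Cauchy--Schwarz and \eqref{spec}, the contribution of one shell has $L^2(\GG^h)$ norm
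\[ \preceq\ T\,\Big(\frac{N^{d-1}}{\alpha T}\Big)^{1/2}\frac b{\sqrt T}\ =\ \alpha^{3/2}N^{-d-2\mu}. \]
Hence $\int_{\GG^h}(\Phi^\le)^2d\om\preceq\alpha N^{-2\mu}r^2$. Let $\GG'$ be the set of $\om_0\in\GG$ such that the mean of $(\Phi^\le)^2$ over the real ball $B_h(\om_0)$ is at most $r^2$. This set is compact. By Fubini's theorem and Markov's inequality, $\meas(\GG\setminus\GG')\preceq\alpha N^{-2\mu}$.

It remains to pass to complex $\om$. Let $\om_0\in\GG'$, and let $\Pi$ be the Taylor polynomial of $\Phi$ at $\om_0$ of degree $\lceil3/\kappa\rceil$. The ratio of the radii $h$ and $\alpha M_1^{-\nu}$ is $N^{-\kappa\nu}$. So Cauchy's estimate gives $|\Phi-\Pi|_1\preceq\alpha N^{-2d}\le r$ on the complex ball of center $\om_0$ and radius $h$. Together with \eqref{far}, this shows that the mean of $|\Pi|_1$ over $B_h(\om_0)$ is $\preceq r$. For a scalar polynomial of this degree, the supremum on the complex ball is at most $C$ times the mean of the modulus on the real ball, by scaling and equivalence of norms. Summing over the components, we get $|\Phi|_1\preceq r$ on the complex ball. This proves \eqref{good}.

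\medskip\noindent{\bf Step 3: The new tori.}
On $\WW(\GG',M_2)$ define
\[ e:=e_1+X_\theta^{-1}R_y\circ u,\qquad A:=X_\theta^{-1}(H'_{yy}\circ u)X_\theta^{-T},\qquad \sigma:=-\Sol_1(e_0+f). \]
By \eqref{twist}, $|\av A^{-1}|\le2|Q^{-1}|$. Put
\[ \lambda:=-\av A^{-1}\av{e+A\sigma_\theta},\qquad p:=\lambda+\sigma_\theta,\qquad q:=X_\theta^{-T}p,\qquad z:=e+Ap . \]
Then $\av z=0$. Since $b\le r$, it follows from (c), \eqref{coh} and \eqref{good} that $|e|,|p|,|q|,|z|\preceq r$. Let $\xi:=\Sol_3z$. On $\WW(\GG',M_3)$,
\[ |\xi|\preceq N^{-1-\mu},\qquad |D_\om\xi-z|\preceq N^{-3d}r . \]
On $\WW(\GG',2M_3)$, Cauchy's estimate applies to all these functions and to $X_\theta$. Each $\theta$--derivative costs a factor $\preceq N$, and an $\om$--derivative costs a factor $\preceq\alpha^{-1}N^d$.

Let $h':=\alpha N'^{-\nu}$. Choose a smooth $\chi:\rn\to[0,1]$ which equals $1$ within distance $h'$ of $\GG'$, vanishes beyond distance $2h'$, and has $|\chi_\om|\le C/h'\preceq\alpha^{-1}N^d$. On the complex $h'$--neighborhood of $\GG'$, set $\chi:=1$. Define
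\[ U:=\mathrm{id}+\chi\xi,\qquad u'=(v',X'):=(v+\chi q,X)\circ U . \]
This map is smooth on $\rn\times\tn$. It is holomorphic on $\WW(\GG',N')$, because $|\xi|\le1/N'$ and $2/N'<1/(2M_3)$. The form $v'\cdot d_\theta X'=U^*(v\cdot d_\theta X+\chi\,p\cdot d\theta)$ is closed.

\medskip\noindent{\bf Step 4: Verification of (a), (b), (c).}
We begin with (c), where $\chi=1$. Since $|q|\le\alpha/N$, Taylor's formula applies in $\mathcal O_N$ and gives
\begin{align*}
H'(v+q,X)&=\av{H\circ u}+\om\cdot\lambda+(e_0+f+D_\om\sigma)+e\cdot p+O(|q|^2),\\
X_\theta^{-1}H'_y(v+q,X)&=\om+z+O(|q|^2).
\end{align*}
By \eqref{coh}, the first expression is a function of $\om$ alone, up to an error $\preceq r^2$. Thus $|e_0'|\preceq\alpha^2N^{-2d-2\mu}$. The second identity gives
\[ e_1'=U_\theta^{-1}\big(z\circ U-D_\om\xi+O(|q\circ U|^2)\big), \]
so $|e_1'|\preceq Nr\cdot N^{-1-\mu}=\alpha N^{-d-2\mu}$. By the choice of $\kappa$, these bounds imply (c) at the scale $N'$.

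For (b), apply the chain rule, with $|\xi_\theta|\preceq N^{-\mu}$ and $|q_\theta|\preceq\alpha N^{-\mu}$. The bounds on $|X_\theta-I|$ and $\alpha^{-1}|v_\theta|$ increase by an amount $\preceq N^{-\mu}$. Since $\alpha|\xi_\om|+|q_\om|\preceq N^{d-1-\mu}$, we also have $\alpha|X'_\om|+|v'_\om|\le2N^\tau\le N'^\tau$.

For (a), note that nothing changes outside the support of $\chi$. On this support, $|X_{\theta\theta}|\preceq N$ gives $\|X'-X\|_{C^1_\theta}\preceq N^{-\mu}$. Moreover
\[ |\partial_\theta^mX'|\preceq N^{m-1}\quad(1\le m\le d),\qquad |X'_\om|\preceq\alpha^{-1}N^{d-1}, \]
and the inverse of $X'$ obeys the same bounds. The definitions give the exact identities
\[ (Y'-Y)\circ X'=\chi\,q\circ U,\qquad (V'-V)\circ X'=\chi\,(X_\theta\circ U)\,D_\om\xi . \]
Let $Z$ be either right--hand side. Then $|\partial^m_\theta Z|\preceq N^mr$ for $0\le m\le d$, and $|Z_\om|\preceq\alpha^{-1}N^dr$. By the chain rule,
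\[ \|Z\circ X'^{-1}\|_{C^d_x}\preceq N^dr=\alpha N^{-\mu},\qquad |\partial_\om(Z\circ X'^{-1})|\preceq\alpha^{-1}N^dr=N^{-\mu}. \]
This proves (a) and the rest of \eqref{concl}.
\end{proof}

\subsection{Iteration of the KAM step and convergence}\label{sec:iter}

We first treat a model defined on the whole space. Let $K=K^{\rm quad}+\widetilde K$, where $K^{\rm quad}$ is a quadratic polynomial with Hessian $Q$ and $\widetilde K\in C^l(\rn)$. Assume that $\|\widetilde K\|_{C^2}$ is so small that the approximations $\widetilde K_{[s]}$ of Lemma~\ref{smooth} have Hessians bounded by $1/(8|Q^{-1}|)$ on their strips. Let $P\in C^l(\rn\times\tn)$ satisfy $\|P\|_{C^l}\le c_0\alpha^2$. We shall choose $N_0$ large and then $c_0\le 1$ small, both independently of $\alpha$.

Put $N_j:=N_0^{(1+4\kappa)^j}$ for $j\ge-1$. For $j\ge0$, put $s_j:=4/N_{j-1}$ and
\[ K_j:=K^{\rm quad}+\widetilde K_{[\alpha s_j]},\qquad H_j:=K_j+P_{[s_j]} . \]
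Both $H_j$ and $H_{j+1}$ are controlled by Lemma~\ref{smooth} on $\mathcal O_{N_j}$. There, $K_{j+1}-K_j$ is independent of $x$, and it is bounded together with its gradient by $C(\alpha s_j)^{l-1}\le C\alpha^2s_j^{l-1}$. The derivatives of order $m\le2$ of $P_{[s_{j+1}]}-P_{[s_j]}$ are bounded by $C\alpha^2s_j^{l-m}$. Since $s_j\le4N_j^{-1+4\kappa}$ and $l>3$, condition \eqref{hyp} holds for $(H,H',N)=(H_j,H_{j+1},N_j)$, with $C_0$ depending only on $d$, $l$ and $\|\widetilde K\|_{C^l}$.

Let $Y_0:=(\partial_yK_0)^{-1}$. The point $Y_0(\om)$ is the fixed point of $y\mapsto y+Q^{-1}(\om-\partial_yK_0(y))$. If $|\im\om|<\alpha N_0^{-\nu}$ and $N_0$ is large, this map is a contraction of the strip $|\im y|\le\alpha s_0/2$ into itself. So $Y_0$ is holomorphic for these $\om$, satisfies $|\partial_\om Y_0|\le2|Q^{-1}|$, and restricts to a diffeomorphism of $\rn$.

We start from
\[ u_0(\om,\theta):=(Y_0(\om),\theta),\qquad \GG_0:=\mathcal B\cap\Delta^\tau_\alpha . \]
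The errors $e_0,e_1$ are $O(c_0\alpha^2)$, so this pair is $(N_0,0)$--adapted to $H_0$ when $c_0$ is small. For large $N_0$ we have $\sum_{j\ge0}N_j^{-\mu/2}\le\delta_*$. Hence Lemma~\ref{step} can be applied indefinitely, and produces pairs $(u_j,\GG_j)$. Let $\GG_\infty:=\bigcap_j\GG_j$. Since $\tau>d-1$, we have $\meas(\mathcal B\setminus\GG_0)\le C\alpha\sum_{k\ne0}|k|^{-\tau-1}\le C\alpha$. By \eqref{concl},
\begin{equation}\label{freq}
\meas(\mathcal B\setminus\GG_\infty)\le C\alpha .
\end{equation}
Also by \eqref{concl}, $X_j\to X$ in $C^1_\theta$ and $Y_j\to Y$ in $C^d_x$, uniformly in $\om\in\rn$. By (a),
\begin{equation}\label{lim}
|X_\theta-I|\le\tfrac14,\qquad \|Y-Y_0\|_{C^d_x}\le\alpha,\qquad |Y(\om,x)-Y(\om',x)|\le C|\om-\om'| .
\end{equation}

Let $\om\in\GG_\infty$. The matrix $Y_x$ is symmetric. Passing to the limit in (c), we find that $H(Y(\om,x),x)$ does not depend on $x$, and that $H_y(Y\circ X,X)=D_\om X$. Differentiating the first relation gives $Y_xH_y=-H_x$ on the graph of $Y(\om,\cdot)$. Hence $(Y\circ X,X)$ satisfies \eqref{inv}, and this graph is a KAM torus with frequency $\om$.

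\subsection{Completion of the proof}

Extend $K$ and $P$ to the whole space by a bounded extension operator for $C^l$; one exists because $\partial\DD$ is Lipschitz. Given $y_*\in\overline\DD$, let $K^{\rm quad}$ be the second--order Taylor polynomial of $K$ at $y_*$. Let $\widetilde K$ be $K-K^{\rm quad}$ multiplied by a standard cut--off which equals $1$ on $B_{2\rho}(y_*)$ and is supported in $B_{3\rho}(y_*)$. Since $K\in C^3$, we have $\|\widetilde K\|_{C^2}=O(\rho)$. For small $\rho$ we thus get a model as in \S\ref{sec:iter}, which agrees with $H$ over $B_{2\rho}(y_*)$. Finitely many balls $B_\rho(y_*)$ cover $\overline\DD$, so it suffices to treat one of them.

Let $\mathcal B$ contain the $1$--neighborhood of $K_y(B_\rho(y_*))$. Take $\alpha:=C_1\sqrt\e$, with $C_1\ge1$ so large that the extended $P$ has norm at most $c_0\alpha^2$, and let $\e$ be small.

Fix $x\in\tn$, and let $y\in\DD\cap B_\rho(y_*)$ satisfy $\dist(y,\partial\DD)>2\alpha$. By \eqref{lim}, the map $Y(Y_0^{-1}(\cdot),x)$ is continuous and within $\alpha$ of the identity. By Brouwer's theorem $y=Y(\om,x)$ for some $\om$, and $\om\in\mathcal B$ because $\alpha$ is small. The graph of $Y(\om,\cdot)$ stays within $2\alpha$ of $\{y\}\times\tn$. So, if $\om\in\GG_\infty$, it is a KAM torus of the original Hamiltonian through $(y,x)$. Otherwise $y$ lies in $Y(\mathcal B\setminus\GG_\infty,x)$, which has measure at most $C\alpha$ by \eqref{freq} and \eqref{lim}.

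The $2\alpha$--neighborhood of $\partial\DD$ also has measure at most $C\alpha$. The union of the graphs with $\om\in\GG_\infty$ is compact, so we may integrate in $x$. Theorem~\ref{A} follows. \qed

\section{Proof of Theorem~\ref{B}}

\subsection{Compact classes of tori}

Choose $\mathscr B$ so that $H_{yy}\ge cI$ and $\|H\|_{C^2}\le C$ for all $H\in K+\mathscr B$. Fix $\bar\om\in\rn$ and a $C^1$ map $\bar u=(\bar v,\bar X):\tn\to\DD\times\tn$, where $\bar X$ is a diffeomorphism homotopic to the identity. Let $\mathcal U_\delta$ be the set of pairs $(\om,u)$, $u=(v,X)$, such that
\[ |\om-\bar\om|\le\delta,\qquad \sup|u-\bar u|\le\delta,\qquad \operatorname{Lip}(u-\bar u)\le\delta, \]
and $v\cdot dX$ is closed in the sense of distributions. This set is compact for uniform convergence.

We always take $\delta\le\delta_1$, with $\delta_1$ small. Then the maps $X$ are uniformly bi--Lipschitz, and each $Y=v\circ X^{-1}$ is the gradient of a $C^{1,1}$ function on $\rn$. For any two such graphs, the segments $[Y(x),Y'(x)]$ lie in $\DD$. In this section, constants depend only on $K,\DD,\mathscr B,\bar\om,\bar u$. In particular, they depend neither on $H$ nor on $\delta$.

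Call $(\om,u)\in\mathcal U_\delta$ \emph{invariant} for $H$ if \eqref{inv} holds. In that case $Y_xH_y=-H_x$ and $Y_x=Y_x^T$ almost everywhere, so $H$ is constant on the graph. Let $\Omega(H)$ be the set of frequencies of the invariant pairs. Invariance, written as an integral equation, passes to uniform limits. Hence $\Omega(H)$ is compact. Moreover, if $H_n\to H$ in $C^1$, then $\Omega(H_n)$ eventually lies in any neighborhood of $\Omega(H)$, so that
\begin{equation}\label{usc}
\meas\big(\Omega(H_n)\setminus\Omega(H)\big)\to0 .
\end{equation}

\begin{lemma}\label{null}
Let $H\in K+\mathscr B$, and let $Z\subset\rn$ be a compact null set. The union $\mathcal E$ of the tori $u(\tn)$, over the invariant pairs $(\om,u)\in\mathcal U_\delta$ with $\om\in Z$, is a null set.
\end{lemma}

\begin{proof}
The set $\mathcal E$ is compact. Fix $x$, and let $\mathcal E_x$ be its section. Let $x(t)\in\rn$ be the lifted angle of the orbit of $(y,x)$, and put $\Theta_t(y):=(x(t)-x)/t$ for $t>0$. This map is $C^1$ near $\mathcal E_x$, and sends $\mathcal E_x$ into the $C/t$--neighborhood of $Z$. It suffices to show that on $\mathcal E_x$ it is injective and has Jacobian at least $c$. Indeed, the area formula then gives $\meas\mathcal E_x=0$ as $t\to\infty$.

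Let $y\ne y'$ in $\mathcal E_x$ lie on graphs $Y,Y'$ with energies $E,E'$, and let $W_x=Y'-Y$ on $\rn$. By convexity, $\frac d{dt}W(x(t))\le E'-E\le\frac d{dt}W(x'(t))$, with strict inequalities at $t=0$. So $x(t)\ne x'(t)$ for $t>0$.

For almost every $\theta$, the columns of $u_\theta(\theta+t\om)$ solve the linearized equation and span a Lagrangian plane. Write any solution of that equation as $u_\theta\,a(t)+(X_\theta^{-T}\beta,0)$. Conservation of the symplectic form shows that $\beta$ is constant, and the equation for the angle gives $\dot a=X_\theta^{-1}H_{yy}X_\theta^{-T}\beta$. Hence, at the point $u(\theta)$,
\[ \frac{\partial x(t)}{\partial y}=X_\theta(\theta+t\om)\Big(\int_0^t\big(X_\theta^{-1}(H_{yy}\circ u)X_\theta^{-T}\big)(\theta+s\om)\,ds\Big)X_\theta(\theta)^T . \]
The integrand is at least $cI$, so the determinant is at least $ct^d$ in modulus. By continuity, this bound holds on the whole torus.
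\end{proof}

\subsection{A necessary condition for persistence}

From now on $\|\cdot\|$ is the normalized $L^2(\tn)$ norm.

\begin{lemma}\label{comp}
There is a function $m(\delta)$, tending to $0$ with $\delta$, with the following property. Let $H\in K+\mathscr B$ and $R\in C^2$. Let $(\om,u),(\om,u')\in\mathcal U_\delta$ be invariant for $H$ and for $H':=H+R$ respectively. Suppose that $f:=R\circ u$ is written as $f=\bar f+D_\om g$, with $g$ Lipschitz. Then, for all $k\ne0$,
\begin{equation}\label{nec}
|f_k|\le\frac{|k\cdot\om|^2}{|k|^2}+C\Big(m(\delta)\|\bar f\|+\|g_\theta\|^2+\sup|R_y|^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Put $\beta:=\sup|R_y|$, $w:=(Y'-Y)\circ X$ and $p:=X_\theta^Tw$. Both graphs are Lagrangian, so $p=\lambda+\sigma_\theta$, with $\lambda\in\rn$ and $\sigma$ Lipschitz on $\tn$. We have $\om=X_\theta^{-1}H_y\circ u$. Define $z$ by $\om+z=X_\theta^{-1}H'_y(v+w,X)$, so that $|z|\le C(|p|+\beta)$.

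The difference $E:=H'(v+w,X)-H(v,X)$ is constant. Expanding $H$ at each end of the segment $[v,v+w]$, we get
\begin{align}
E&=\om\cdot p+\mathcal Q+f+O(\beta|p|),\label{E1}\\
E&=(\om+z)\cdot p-\mathcal Q'+f+O(\beta|p|),\label{E2}
\end{align}
where $\mathcal Q$ and $\mathcal Q'$ lie between $c|p|^2$ and $C|p|^2$.

The map $\Psi:=X^{-1}\circ X'$ is bi--Lipschitz and homotopic to the identity, and $D_\om\Psi=(\om+z)\circ\Psi$ almost everywhere. Let $\varrho$ be the density of $\Psi_*d\theta$. Since $\bar X_\theta$ is uniformly continuous, $|\varrho-1|\le m(\delta)$ for a function $m$ as in the statement. For $\eta\in\rn$ and Lipschitz $\varphi$ on $\tn$,
\begin{equation}\label{rot}
\av{\varrho\,(\om+z)\cdot(\eta+\varphi_\theta)}=\av{D_\om(\eta\cdot\Psi+\varphi\circ\Psi)}=\eta\cdot\om .
\end{equation}
Average \eqref{E1} with weight $1$ and \eqref{E2} with weight $\varrho$, and subtract. By \eqref{rot}, the terms linear in $p$ cancel. Using \eqref{rot} once more, with $\eta=0$ and $\varphi=g$, we obtain
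\[ c\|p\|^2\le\av{(\varrho-1)f}+C\beta\|p\|=\av{(\varrho-1)\bar f}-\av{\varrho\,z\cdot g_\theta}+C\beta\|p\| . \]
Therefore $\|p\|^2\le C(m(\delta)\|\bar f\|+\|g_\theta\|^2+\beta^2)$. Finally, the $k$--th Fourier coefficient of \eqref{E1} gives
\[ |f_k|\le\frac{|k\cdot\om|}{|k|}\,\|p\|+C(\|p\|^2+\beta^2), \]
and \eqref{nec} follows.
\end{proof}

\subsection{Removing a fraction of the frequencies}

\begin{lemma}\label{kill}
Assume $\bar\om_d\ne0$. There are $\delta,c_*,C_*>0$ such that the following holds for the class $\mathcal U_\delta$. For every smooth $H\in K+\mathscr B$ and every $\vartheta\in(0,1)$, there is $R\in C_c^\infty(\DD\times\tn)$ with
\[ \|R\|_{C^{l_*}}\le C_*\vartheta^2,\qquad \meas\Omega(H+R)\le(1-c_*\vartheta)\meas\Omega(H). \]
\end{lemma}

\begin{proof}
We may assume $\meas\Omega(H)>0$. We shall choose a large $\Lambda$, then a large $L$, then $\delta$, all independent of $H$ and $\vartheta$. Constants $c,C$ do not depend on these three parameters. The scale $N$ is chosen last, and may depend on everything.

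\medskip\noindent{\bf Step 1: The perturbation.}
Some invariant torus passes within $\delta$ of $\bar u(0)$, and on it $|H_y|=|X_\theta\om|\ge c$. So, if $\delta_1$ is small, the Hamiltonian vector field at $\bar u(0)$ has length at least $c$. Let $w\in\mathbb R^{2d-1}$ be Euclidean coordinates, centered at $\bar u(0)$, on the hyperplane orthogonal to this vector. Then $(t,w)\mapsto\phi^t_H(w)$ is a smooth chart on $\{|t|,|w|<4\rho\}$. The radius $\rho\le1/4$ and the bi--Lipschitz constants of this chart are uniform in $H$, because $\|H\|_{C^2}\le C$.

Fix smooth compactly supported functions $\chi,\varphi$ with values in $[0,1]$, such that $\chi=1$ on $[-\rho,\rho]$, $\chi=0$ outside $[-2\rho,2\rho]$, and $\varphi=1$ on $[-1,1]^{2d-1}$. For $n\in\mathbb Z^{2d-1}$ with $|n|\le2\rho N$, let $\psi_n:=\chi(t)\varphi(Nw-n)$. With independent uniform signs $\varsigma_n=\pm1$, put
\[ R:=a\sum_n\varsigma_n\psi_n,\qquad a:=\Lambda\vartheta^2N^{-l_*},\qquad b:=aN^{-(d-1)/2}=\Lambda\vartheta^2N^{-2d}. \]
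The supports of the $\psi_n$ have bounded overlap. In a derivative of order $j\le l_*+1$, the terms of size $N^j$ involve only first derivatives of the chart. Thus $\|R\|_{C^j}\le a(CN^j+C_HN^{j-1})$, where only $C_H$ depends on $H$. For large $N$, interpolation gives
\begin{equation}\label{size}
\|R\|_{C^{l_*}}\le C\Lambda\vartheta^2,\qquad \|R\|_{C^1}\le CaN .
\end{equation}

\noindent{\bf Step 2: Resonant coefficients are large.}
For $\om\in\Omega(H)$, choose a pair $(\om,u)$ invariant for $H$, and let $f:=R\circ u$. Note that $u$ does not depend on the signs. We use three facts.
\begin{itemize}
\item If $\theta,\theta'$ lie in the support of the same $\psi_n\circ u$, then $\theta-\theta'$ belongs to
\[ \mathcal T:=\{s\om+\eta:\ |s|\le1,\ |\eta|\le C/N\}\subset\tn . \]
To see this, flow both points to $\{t=0\}$, and use \eqref{inv} and the bi--Lipschitz bound on $u$.
\item At most $CN^{d-1}$ of the functions $\psi_n\circ u$ are non--zero. Indeed, $u(\tn)$ is covered by $CN^d$ balls of radius $1/N$, each of which meets boundedly many supports. A support that meets the torus contains an orbit segment of the torus of length $c$, and so it meets at least $cN$ of these balls.
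\item $\sum_n\av{\psi_n\circ u}\ge c$, because $\sum_n\psi_n\ge1$ on a fixed ball around $\bar u(0)$.
\end{itemize}
Let $|k|\le c_1N$ and $|k\cdot\om|\le N^{1-d}$, where $c_1\le 1$ is a small constant. By the first fact, $k\cdot\theta$ varies by at most $1$, modulo $2\pi$, on the support of $\psi_n\circ u$. Hence $|(\psi_n\circ u)_k|\ge\frac12\av{\psi_n\circ u}$. By the other two facts and Cauchy--Schwarz,
\[ \EE|f_k|^2=a^2\sum_n|(\psi_n\circ u)_k|^2\ge ca^2N^{1-d}=cb^2 . \]
Since $\EE|f_k|^4\le3(\EE|f_k|^2)^2$, the Paley--Zygmund inequality gives a constant $c_2$ such that
\begin{equation}\label{PZ}
\mathbb P\big(|f_k|\ge c_2b\big)\ge1/12 .
\end{equation}

\noindent{\bf Step 3: Choice of the frequencies.}
Let $\Res(M,\eta)$ be the set of $\om$ such that $|k\cdot\om|\le\eta$ for some $k$ with $0<|k|\le M$. For a constant $c_3<c_1$, put
\[ M:=c_3L^{-1/(d-1)}N,\qquad T:=\frac{N^{d-1}}{L\vartheta}, \]
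and
\[ \Omega_N:=\big(\Omega(H)\cap\Res(c_1N,\vartheta N^{1-d})\big)\setminus\big(\Res(c_3N,\vartheta N^{1-d})\cup\Res(M,1/T)\big). \]
We apply Lemma~\ref{dens} to the first resonant set with $t=c_1^{d-1}\vartheta$, and to each of the other two with $t=c_3^{d-1}\vartheta$. If $c_3$ is small enough, independently of $L$, then for large $N$
\begin{equation}\label{frac}
\meas\Omega_N\ge c\,\vartheta\meas\Omega(H).
\end{equation}
For each $\om\in\Omega_N$, fix $k$ with $c_3N<|k|\le c_1N$ and $|k\cdot\om|\le\vartheta N^{1-d}$.

\medskip\noindent{\bf Step 4: Condition \eqref{nec} fails with positive probability.}
Let $\om\in\Omega_N$. We have $f=\bar f+D_\om g$, where
\[ \bar f:=\frac1T\int_0^Tf(\cdot+s\om)\,ds,\qquad g:=-\int_0^T\Big(1-\frac sT\Big)f(\cdot+s\om)\,ds . \]
Let $\mathcal Z:=\{s\in[-T,T]:\ s\om\in\mathcal T\}$. If $L$ is large, the width $C/N$ of $\mathcal T$ is at most $1/(2M)$. Then, for each $s\in\mathcal Z$, the interval $[s-2,s+2]$ contains a subinterval of length $c/M$ whose points $s'$ satisfy $\dist(s'\om,2\pi\zn)\le1/M$. Integrating in $s$ and using Lemma~\ref{ret}, we get
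\[ \meas\mathcal Z\le CTM^{1-d}\le CLTN^{1-d}. \]
The covariances $\EE f(\theta)f(\theta')$ and $\EE f_\theta(\theta)\cdot f_\theta(\theta')$ vanish unless $\theta-\theta'\in\mathcal T$. They are bounded by $Ca^2$ and $Ca^2N^2$ respectively. Hence
\[ \EE\|\bar f\|^2\le\frac{Ca^2}T\meas\mathcal Z\le CLb^2,\qquad \EE\|g_\theta\|^2\le Ca^2N^2T\meas\mathcal Z\le\frac{C\Lambda}L\,b . \]
Let $\Xi$ be the right--hand side of \eqref{nec}. Using also \eqref{size} and the choice of $k$, we obtain
\[ \EE\,\Xi\le Cb\Big(\frac1\Lambda+m(\delta)\sqrt L+\frac\Lambda L+\Lambda N^{1-d}\Big). \]
Choose $\Lambda$, $L$, $\delta$ and $N$, in this order, so that $\EE\,\Xi\le c_2b/24$. By Markov's inequality and \eqref{PZ}, we have $|f_k|>\Xi$ with probability at least $1/24$. In that event $\om\notin\Omega(H+R)$, by Lemma~\ref{comp}.

Integrating over $\Omega_N$ and using \eqref{frac}, we find signs for which
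\[ \meas\big(\Omega(H)\setminus\Omega(H+R)\big)\ge c\,\vartheta\meas\Omega(H). \]
On the other hand, $\meas(\Omega(H+R)\setminus\Omega(H))\to0$ as $N\to\infty$, by \eqref{usc} and \eqref{size}. The lemma follows.
\end{proof}

\subsection{Completion of the proof}

Fix a class $\mathcal U_\delta$ as in Lemma~\ref{kill}, and let $\eta>0$. By \eqref{usc}, the set
\[ \{P\in\mathscr B:\ \meas\Omega(K+P)<\eta\} \]
is open. It is also dense. Indeed, start from a smooth $P\in\mathscr B$, and apply Lemma~\ref{kill} $n$ times in succession with $\vartheta=n^{-2/3}$. Since $l\le l_*$, the sum of the $C^l$ norms of the corrections is at most $Cn^{-1/3}$; in particular we stay in $\mathscr B$ for large $n$. The measure of the frequency set is multiplied by at most $\exp(-c_*n^{1/3})$. Both quantities tend to $0$.

By Baire's theorem, $\meas\Omega(K+P)=0$ for $P$ in a dense $G_\delta$ subset of $\mathscr B$. For such $P$, the invariant tori of the class form a null set, by Lemma~\ref{null}.

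The pairs $(\bar\om,\bar u)$ form a separable metric space in the $C^1$ topology. By the Lindel\"of property, countably many classes as in Lemma~\ref{kill}, chosen independently of $P$, contain all KAM tori with $\om_d\ne0$. We intersect the corresponding dense $G_\delta$ sets. The KAM tori with $\om_d=0$ also lie in countably many classes, and they form a null set for every $P\in\mathscr B$, by Lemma~\ref{null}. This proves Theorem~\ref{B}. \qed

\appendix

\section{Reminder on analytic smoothing}

The following classical result is in \cite[Lemma~3]{Sal}; see also \cite{Kou}. The approximation is a convolution, so it commutes with derivatives.

\begin{lemma}[Jackson, Moser, Zehnder]\label{smooth}
Let $f\in C^l(\mathbb R^n)$. There are real entire functions $f_{[s]}$, $0<s\le1$, periodic in each variable in which $f$ is periodic, with the following properties. For every multi--index $\beta$ of order $j\le l$, and for $0<s'\le s$,
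\begin{align*}
|\partial^\beta f_{[s]}|&\le C\|f\|_{C^j}&&\text{if }\max_i|\im z_i|\le s,\\
|\partial^\beta(f_{[s]}-f_{[s']})|&\le C\|f\|_{C^l}\,s^{l-j}&&\text{if }\max_i|\im z_i|\le s',\\
|\partial^\beta(f_{[s]}-f)|&\le C\|f\|_{C^l}\,s^{l-j}&&\text{on }\mathbb R^n,
\end{align*}
where $C$ depends only on $n$ and $l$.
\end{lemma}

\section{Two arithmetic lemmata}

Both statements are of a standard kind in Diophantine approximation. The sets $\Res(M,\eta)$ were defined in Step~3 of the proof of Lemma~\ref{kill}.

\begin{lemma}\label{dens}
Let $I_0\subset\{\om_d\ne0\}$ be a closed cube. There are $c,C>0$ with the following property. If $F\subset I_0$ is measurable and $t\in(0,1]$, then for all sufficiently large $M$,
\[ ct\meas F\le\meas\big(F\cap\Res(M,tM^{1-d})\big)\le Ct\meas F . \]
\end{lemma}

\begin{proof}
We approximate $F$ in measure by a finite union of non--overlapping cubes. It then suffices to prove the bounds, up to an error $o(1)$ as $M\to\infty$, when $F$ is a cube, of side $\ell$ say. Write $k=(k',k_d)$ and $\om=(\om',\om_d)$, and put $\eta:=tM^{1-d}$. Note that
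\begin{equation}\label{harm}
M^{1-d}\sum_{0<|k'|\le M}|k'|^{-1}\to0 .
\end{equation}

\emph{Upper bound.} Vectors with $k'=0$ do not contribute for large $M$. If $k'\ne0$, let $k_i$ be its largest component in modulus. On a segment of length $\ell$ in the $i$--th direction, the set where $\dist(k'\cdot\om',\om_d\mathbb Z)\le\eta$ has length at most $C\eta(\ell+|k'|^{-1})$. Sum over $k'$, use \eqref{harm}, and integrate over the segments.

\emph{Lower bound.} By the pigeonhole principle, $I_0\subset\Res(M,C_2M^{1-d})$ for some $C_2\ge1$. By \eqref{harm}, the $\om'$ for which a vector with $k_d=0$ can occur here form a set of measure $o(1)$. For any other $\om'$, the segment of $F$ above $\om'$ is covered by finitely many intervals $\{\om_d:\ |k\cdot\om|\le C_2M^{1-d}\}$, each of length at most $2C_2M^{1-d}$. By Vitali's covering lemma, some disjoint intervals among those meeting the segment have total length at least $\ell/3$. At most two of them leave the segment. Shrinking the others about their centers by the factor $t/C_2$ produces subsets of $\Res(M,\eta)$. Integrating in $\om'$ concludes the proof.
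\end{proof}

\begin{lemma}\label{ret}
If $M\ge d$ and $\om\notin\Res(M,1/T)$, then
\[ \meas\{s\in[-2T,2T]:\ \dist(s\om,2\pi\zn)\le1/M\}\le CTM^{-d}, \]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\mathcal F\ge0$ be the product of $d$ Fej\'er kernels of order $\lfloor M/d\rfloor$. It has average $1$ and spectrum in $\{|k|\le M\}$, and $\mathcal F(\theta)\ge cM^d$ for $|\theta|\le1/M$. Let $W(s):=\big(\sin(s/2T)/(s/2T)\big)^2$. This function is at least $1/2$ on $[-2T,2T]$ and has integral $2\pi T$, and its Fourier transform is supported in $[-1/T,1/T]$. By the assumption on $\om$, only the zero mode of $\mathcal F$ contributes to $\int W(s)\mathcal F(s\om)\,ds$. This integral therefore equals $2\pi T$, and the claim follows.
\end{proof}

\end{document}
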